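\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RV}{\mathcal V}
\newcommand{\Fl}{\mathcal F}
\newcommand{\Neu}{\mathcal N}
\newcommand{\Hh}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}

\title{Renormalized Area Determines the Bulk Metric:\\ Catenoidal Necks as Point Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
\noindent We prove that the renormalized volumes of the $m$-dimensional minimal submanifolds of a partially even, asymptotically hyperbolic manifold determine the metric on an open neighborhood of infinity. This holds for every $m\ge2$ and every codimension, with no analyticity or curvature assumption. For even $m$ the volumes also determine the conformal infinity. If the manifold is swept out by nondegenerate minimal submanifolds, it is determined globally. This applies to hyperbolic space and its small perturbations. The proof joins two nearby minimal submanifolds by a small catenoid, which acts as a point source in the bulk.
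\end{abstract}

\section{Introduction}
Let $(M^{n+1},g)$ be conformally compact and asymptotically hyperbolic. A metric $\omega_0$ in the conformal infinity $c(g)$ identifies a collar of $\p M$ with $[0,x_0)\times\p M$ so that
\begin{equation}\label{NormalForm}
g=\frac{dx^2+\omega_x}{x^2}.
\end{equation}
Let $Y^m$, $2\le m\le n$, be a minimal submanifold that reaches $\p M$. The volume of $Y\cap\{x>\delta\}$ has an expansion as $\delta\to0$, whose constant term is the \textbf{renormalized volume} $\RV(Y)$ \cite{GW}. For $\gamma^{m-1}\subset\p M$ we set
\[
\mathcal D_g(\gamma)=\{\RV(Y): Y \text{ is minimal and } \p Y=\gamma\}.
\]
Marx-Kuo \cite{MK} showed that, for even $m$ and known $\omega_0$, renormalized volumes determine the asymptotic expansion of $\omega_x$ at $x=0$. For $m=2$ he also recovered $c(g)$. The expansion does not determine a smooth metric at any interior point. In this paper we recover the metric itself.

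\subsection{Motivation}
In the AdS/CFT correspondence, renormalized volumes of minimal submanifolds compute boundary quantities such as Wilson loops \cite{GW} and entanglement entropy \cite{RT}. Bulk reconstruction asks whether these quantities fix the geometry of $M$. The question is also an analogue of boundary rigidity, with minimal submanifolds in place of geodesics. The boundary lies at infinite distance, so there is no known exterior region from which to start. Producing such a region is the main difficulty.

\section{Statement of Results}
Throughout, $(M,g)$ and $(M',g')$ are connected and partially even of order $m$, and $\p M=\p M'$. Minimal submanifolds are immersed, and their boundaries may be disconnected; see \S\ref{Background}. We say that \textbf{the data agree} over an open set $\mathcal O\subset\p M$ if
\[
\mathcal D_g(\gamma)=\mathcal D_{g'}(\gamma)\qquad\text{for all }\gamma\subset\mathcal O .
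\]
These are sets of numbers. We are not told which submanifold, topological type or Morse index produces a given value. For odd $m$, $\RV$ depends on $\omega_0$, and we then require the representatives used for $g$ and $g'$ to coincide on $\mathcal O$.

\begin{theorem}\label{ConfThm}
Let $m$ be even. If the data agree over $\mathcal O$, then $c(g)=c(g')$ on $\mathcal O$.
\end{theorem}

\begin{theorem}\label{CollarThm}
Let $2\le m\le n$ and suppose that the data agree over $\mathcal O$. Write both metrics in the form \eqref{NormalForm}, with representatives that coincide on $\mathcal O$ (for odd $m$, those defining the data). Then $\omega_x=\omega'_x$ on a neighborhood of $\mathcal O$ in $\overline M$.
\end{theorem}

For $\mathcal O=\p M$ this gives an isometry between collars. It can be continued into the bulk under a hypothesis on $g$ alone.

\begin{theorem}\label{GlobalThm}
Suppose that the data agree over $\p M$. Let $\mathcal S$ be a path-connected family of connected, nondegenerate $g$-minimal submanifolds with embedded boundaries. Assume that every neighborhood of $\p M$ contains a member of $\mathcal S$.
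\begin{enumerate}
\item The collar isometry continues to a local isometry from a tubular neighborhood of each $Y\in\mathcal S$ into $M'$.
\item Suppose that $\p M$ is connected, and that one can choose, continuously in $q\in M$, a member $Y_q\in\mathcal S$ and a point of $Y_q$ lying over $q$. Then there is an isometry $(M,g)\to(M',g')$ equal to the identity on $\p M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{FoliationCor}
Let $m=n$ and let $\p M$ be connected. Suppose that $M$ is foliated by a smooth family $Y_s$, $0<s<1$, of connected minimal hypersurfaces whose embedded boundaries move with nowhere vanishing normal velocity. If the data agree over $\p M$, then $(M',g')$ is isometric to $(M,g)$.
\end{corollary}

\begin{corollary}\label{HypCor}
Let $2\le m\le n$, and let $g$ be the hyperbolic metric on the ball or a sufficiently small partially even perturbation of it. If the data agree over $\p M$, then $(M',g')$ is isometric to $(M,g)$.
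\end{corollary}

We outline the proof. Take two minimal submanifolds at distance of order $\eps$, and join them by a small catenoid at a point $p$. To leading order, this changes the first variation of $\RV$ by the functional that evaluates Jacobi fields at $p$. The data provide a $g'$-minimal submanifold with the same first variation, about which nothing else is known. An energy estimate shows that it too is concentrated on two sheets joined at finitely many points. This matches points of $M$ with points of $M'$, and contact geometry shows that the matching is an isometry. No Calder\'on problem is solved.

The dilations we use come from \cite{GGSU,MK}. The gluing follows the methods of \cite{MP,KM}. Representing points by evaluation functionals is the Poisson embedding idea of Lassas--Liimatainen--Salo \cite{LLS}.

\medskip\noindent\textbf{Remark.} The strongest statement would be a global isometry with no hypothesis on $g$. We do not prove it: our continuation stops at degenerate submanifolds. We also use the volumes of unstable submanifolds, so the problem with least volumes alone is not addressed. Theorems \ref{ConfThm} and \ref{CollarThm} use only embedded boundaries made of one or two small spheres. In Theorem \ref{GlobalThm}, two boundary components may cross.

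\section{Background}\label{Background}
Put $k=n+1-m$ and $\mu=m-\frac14$.

\subsection{Partially even metrics}
As in \cite{BMW,MK}, $g$ is \textbf{partially even of order $m$} if $\omega_x$ is polyhomogeneous and equals an even polynomial in $x$ modulo $O(x^m|\log x|^N)$. For even $m$, neither this condition nor $\RV$ depends on $\omega_0$. Convergence of metrics means smooth convergence in the interior and of the polynomial coefficients, together with convergence of $x^{-\mu}$ times the remainder and all its conormal derivatives.

\subsection{Minimal submanifolds}
A \textbf{boundary} is a smooth immersion $\gamma$ of a closed $(m-1)$-manifold in $\p M$ such that distinct points have distinct image germs. We identify nearby boundaries with sections of $N\gamma$. A \textbf{filling} of $\gamma$ is an immersed compact $m$-manifold $\overline Y\subset\overline M$ with boundary $\gamma$, minimal interior and no closed component. We require the usual regularity at infinity: there $Y$ is a graph $(s,x)\mapsto(x,\exp_s f(s,x))$ over $\gamma\times[0,x_1)$, with a conormal expansion
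\[
f=f_{\rm loc}+x^{m+1}\Neu(Y)+O(x^{m+1+\alpha}),\qquad\alpha>0 .
\]
Here $f_{\rm loc}=O(x^2)$ is determined locally by $\gamma$ and $g$. It is an even polynomial of degree at most $m$, plus a term $x^{m+1}\log x$ if $m$ is odd. The set $\mathcal D_g(\gamma)$ is taken over all fillings.

We use three standard facts. The H\"older spaces $C^{j,\alpha}$ are those of the metric $g$.

\medskip\noindent\textbf{(A) Deformation} \cite{Edge,Lee,AM,MKvar}. The Jacobi operator $J=\Delta^\perp-m+O(x)$ has indicial roots $-1$ and $m$. It is Fredholm of index zero from $x^\mu C^{2,\alpha}$ to $x^\mu C^{0,\alpha}$. Solutions in this space of the Jacobi or minimal submanifold equation have conormal expansions as above. We call $Y$ \textbf{nondegenerate} if $J$ is invertible. The implicit function theorem then gives a \textbf{branch} of fillings $Y_\gamma$, smooth in $\gamma$ and continuous in $g$. Its velocity in a direction $\phi\in C^\infty(N\gamma)$ is a Jacobi field $v_\phi=O(x^{-1})$.

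\medskip\noindent\textbf{(B) Unique continuation.} By \cite{UC}, a section with $|\Delta w|\le C(|w|+|\n w|)$ that vanishes to infinite order at infinity vanishes near infinity. There is no indicial root above $m$. Hence a Jacobi field that is $o(x^m)$ vanishes near infinity, and two minimal ends with the same $\gamma$ and $\Neu$ coincide near infinity. We also use unique continuation in the interior. It implies that distinct points of a filling have distinct image germs.

\medskip\noindent\textbf{(C) First variation} \cite{AM,MKvar}. The derivative of the volume of $Y\cap\{x>\delta\}$ along a branch is a boundary integral. Its constant term is
\begin{equation}\label{FirstVar}
d\RV(\phi)=-(m+1)\int_\gamma\langle\Neu(Y),\phi\rangle+L_\gamma(\phi).
\end{equation}
The term $L_\gamma$ depends only on $\gamma$ and on $g$ near infinity. By parity it vanishes for even $m$.

\medskip
If $\p Y$ is a union of components of $\p Z$, then near $\p Y$ the filling $Z$ is the normal graph of some $w=O(x^m)$ over $Y$. With $\nn$ the outward conormal, we define the \textbf{flux}
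\begin{equation}\label{Flux}
\begin{split}
\Fl(Z,Y;\phi)&=-(m+1)\int_{\p Y}\langle\Neu(Z)-\Neu(Y),\phi\rangle\\
&=\lim_{\delta\to0}\int_{Y\cap\{x=\delta\}}\big(\langle v_\phi,\n_\nn w\rangle-\langle w,\n_\nn v_\phi\rangle\big).
\end{split}
\end{equation}
By \eqref{FirstVar}, it is the difference of the first variations of $\RV$ at $Z$ and at $Y$.

For $\xi\in N_pY$ put $\ev_\xi(\phi)=\langle\xi,v_\phi(p)\rangle$, and let $E_p=\{\ev_\xi:\xi\in N_pY\}$. Primes will denote the same objects for $g'$.

\begin{lemma}\label{Runge}
Let $Y$ be connected and nondegenerate. The $2$-jets of $v_\phi$ at finitely many distinct points $p_j$ can be prescribed freely, subject to $Jv(p_j)=0$. In particular $\dim E_p=k$, and the sum of the spaces $E_p$ is direct.
\end{lemma}
\begin{proof}
A linear relation among the jets is a distribution $T$ of order at most two, supported on $\{p_j\}$, that annihilates every $v_\phi$. By Green's formula the $x^m$ coefficient of $w=J^{-1}T$ is orthogonal to every $\phi$. By (B), $w$ vanishes near infinity, hence on the connected set $Y\setminus\{p_j\}$. Ellipticity forces $w$ to have order zero. So $T=Jw$ is a combination of the equations $Jv(p_j)=0$.
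\end{proof}

The next lemma uses the moduli space argument of \cite{White,AM}.

\begin{lemma}\label{Generic}
Suppose that the data agree over $\mathcal O$. There is a dense set of \textbf{generic} boundaries in $\mathcal O$ with the following property. Every filling for either metric is nondegenerate and has a \textbf{partner}: a filling for the other metric with the same $\RV$ and the same $d\RV$.
\end{lemma}
\begin{proof}
Let $Z$ be any filling. By (B) and Green's formula, finitely many boundary variations cover the cokernel of $J$. So the solutions near $Z$ form a manifold, on which the boundary map is Fredholm of index zero. Its critical points are the degenerate fillings. After shrinking the neighborhood, its critical values form a closed set, which is nowhere dense by Sard's theorem on finite-dimensional slices. Countably many such neighborhoods cover all fillings. Thus, for a residual set of boundaries, all fillings are nondegenerate and lie in a fixed countable collection of branches.

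For each pair of a $g$-branch and a $g'$-branch, discard the frontier of the set on which their volumes agree. This frontier is nowhere dense. At a remaining boundary, two branches with equal volumes have equal volumes on a neighborhood.
\end{proof}

\subsection{Background on inverse problems}
The earlier interior results that we know of concern compact manifolds. Alexakis--Balehowsky--Nachman \cite{ABN} treat certain three-balls foliated by minimal discs. C\^arstea--Lassas--Liimatainen--Tzou \cite{CLLT} recently treated general three-manifolds with a known exterior collar, assuming that both metrics have minimal foliations with matching area maps. They use the two-dimensional Calder\'on problem, and need only small perturbations of the leaves. Within a conformal class there are results of Busch--Liimatainen--Salo--Tzou \cite{BLST} for hypersurfaces near analytic metrics, and of Alvarez--Lefeuvre--Lowe--Smith \cite{ALLS} in three-balls. We use more submanifolds than these works do. In return, we need no known exterior, no hypothesis on the second metric, and no restriction on dimension or codimension.

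\section{Preliminaries and Notation}
\subsection{Dilation maps}
Take coordinates $y$ centered at $y_0\in\p M$ in which $\omega_0(y_0)$ is Euclidean. Let $g_\delta$ be the pullback of $g$ by $z=(x,y)\mapsto\delta z$. As $\delta\to0$ it converges to $g_\Hh=(dx^2+dy^2)/x^2$ on bounded sets, uniformly in $y_0$. Let $S_0$ be the unit sphere of an $m$-plane $P\subset\R^n$, and let $H_0$ be the hemisphere over it, with top $o=(1,0)$. On $H_0$ we have $J=\Delta-m$, so $H_0$ is nondegenerate.

\begin{lemma}\label{Trap}
Let $\mathcal U$ be a neighborhood of $\overline H_0$ in the closed half-space. If $\delta$ is small and $\Gamma$ lies close enough to $S_0$ as a set, then every filling $Z\subset M$ of $\Gamma$ lies in $\mathcal U$.
\end{lemma}
\begin{proof}
Work in a chart where $g$ is $\eta$-close to $g_\Hh$ in $C^2$, with $\eta$ small. After dilation its radius tends to infinity. Let $\ell$ be the hyperbolic sine of the signed distance to a hyperplane. Its hyperbolic Hessian is $\ell g_\Hh$, so $\Delta_Z\ell>0$ where $\ell>C\eta$. Hence
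\begin{equation}\label{Barrier}
\ell\le C\eta\ \text{ on $Z$, whenever $Z\cap\{\ell\ge0\}$ is a compact subset of the chart.}
\end{equation}
Apply this to the half-ball of radius $|y|/2$ about $(0,y)$, for $|y|\ge5$. We get $x\ge|y|/5$ on $Z$. So $|z|/x\le6$ on $Z\cap\{|z|\ge10\}$, in the inner half of the chart.

The function $|z|/x$ is the hyperbolic cosine of the distance to the vertical axis. Its hyperbolic Hessian has trace at least $m-1$ on every $m$-plane, so $\Delta_Z(|z|/x)\ge\frac12$ in this region. The function $\log|z|$ has bounded gradient and Hessian. For a large fixed $L$ and $R_1=10e^L$, it follows that
\[
|z|/x-7L^{-2}\log^2(|z|/R_1)
\]
is strictly subharmonic on $Z\cap\{|\log(|z|/R_1)|\le L\}$. It is negative at both ends and positive where $|z|=R_1$. So $Z$ misses $\{|z|=R_1\}$. Every component has boundary, hence $Z\subset\{|z|<R_1\}$.

In this bounded region $\eta\to0$ as $\delta\to0$. Every point outside $\overline H_0$ lies in an open half-space whose closure misses $\overline H_0$, so \eqref{Barrier} completes the proof.
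\end{proof}

\subsection{Minimal fibrations}\label{Fibrations}
Let $Y$ be nondegenerate. Given variations $\phi_1,\dots,\phi_k$ and a small section $\sigma$, let $Y_t$ be the filling of $\sigma+t^b\phi_b$ on the branch of $Y$. We use two settings.
\begin{enumerate}
\item[(I)] The metric is $g_\delta$ and $Y$ is close to $H_0$. Fix $p_0\in H_0$ within distance $R$ of $o$, and put $U=\cosh d_\Hh(p_0,\cdot)$. Let $e_b$ be a parallel orthonormal normal frame on $H_0$. The $\phi_b$ are close to the variations whose Jacobi fields on $H_0$ are $Ue_b$. The $Y_t$ then fiber a small fixed neighborhood $\mathcal U$ of $\overline H_0$, on which $U\asymp1/x$. Smallness here depends only on $R$.
\item[(II)] The $v_{\phi_b}$ are independent at a point $q\in Y$. The local sheets of the $Y_t$ fiber a ball $\mathcal U$ of small radius $r$ about $q$, and we put $U=1$.
\end{enumerate}
Regard $t$ as a map $\mathcal U\to\R^k$, and write $t^\perp=(t^2,\dots,t^k)$. For a variation $\phi$, let $X$ be the vector field equal to $v_\phi$ on each fiber. Let $X_b$ correspond to $\phi_b$, so that $dt^c(X_b)=\delta^c_b$. Then
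\[
|X|+|\n X|\le CU,\qquad|\n t|\le C/U,\qquad|\mathcal L_Xg|+|\n\mathcal L_Xg|\le C .
\]
In (I) these bounds hold because $X$ is tangent to $\p M$ and $C^1$ up to it, with conormal first derivatives.

Let $P_T$ and $P_N=\sum X_b\otimes dt^b$ be the projections tangent and normal to the fibers. The \textbf{tilt} of an $m$-plane $\Pi$ is given by
\[
\tau^2=\tr(P_\Pi P_N)=\langle\n^\Pi t^b,X_b\rangle .
\]
Define vector fields $W_b$ tangent to the fibers by
\[
\langle W_b,e\rangle=\langle\n_eX,X_b\rangle-\langle X,\n_eX_b\rangle .
\]

\begin{lemma}\label{Killing}
We have $|W_b|\le CU$, and for every $m$-plane $\Pi$,
\[
\dv_\Pi X=\langle W_b,\n^\Pi t^b\rangle+O(\tau^2),\qquad\dv_\Pi W_b=O(U\tau).
\]
\end{lemma}
\begin{proof}
Put $K=\mathcal L_Xg$. If $e$ is tangent to the fibers, so is $[X_b,e]$. It follows that $\langle W_b,e\rangle=K(X_b,e)$, and hence $|W_b|+|\n W_b|\le CU$. Since $P_TP_\Pi P_T=P_T+O(\tau^2)$ and $P_NP_\Pi P_N=O(\tau^2)$,
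\[
\dv_\Pi X=\tfrac12\tr(KP_\Pi)=\tfrac12\tr(KP_T)+\langle W_b,\n^\Pi t^b\rangle+O(\tau^2).
\]
The first term on the right vanishes because $X$ is normal to minimal fibers. Finally, the divergence of $W_b$ along a fiber is $\langle JX,X_b\rangle-\langle X,JX_b\rangle=0$.
\end{proof}

\subsection{An energy estimate}
For small $\eps>0$ put $t_\pm=(\pm\eps,0,\dots,0)$, $Y_\pm=Y_{t_\pm}$ and $\rho=\min_\pm|t-t_\pm|$. The natural size of the flux through one neck is
\[
F=\eps^{m-1}\quad(m\ge3),\qquad F=\eps/\log(1/\eps)\quad(m=2).
\]
Note that $F=o(\eps)$.

Call a filling $Z$ of $\p Y_+\sqcup\p Y_-$ \textbf{admissible} if $\Fl(Z,Y_\pm;\phi_1)=O(F)$. In (I) we put $Z^\circ=Z$, which lies in $\mathcal U$ by Lemma \ref{Trap}. In (II) we also require $Z$ to be the union of a compact piece $Z^\circ\subset\mathcal U$ and two normal graphs. These are graphs over $Y_\pm$ minus a disc about $q$, of size $O(F)$ in $x^\mu C^{2,\alpha}$.

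In both settings $Z^\circ$ has two boundary parts $\p_\pm$, which lie at infinity in (I). We have
\begin{equation}\label{BoundaryFlux}
\int_{\p_\pm}\big\langle X-(t-t_\pm)^bW_b,\nn\big\rangle=\Fl(Z,Y_\pm;\phi)+O(F^2).
\end{equation}
Indeed, the normal displacement is $w=(t-t_\pm)^bX_b$ to first order, and the integrand is then the Wronskian in \eqref{Flux}. In (II), Green's formula moves this Wronskian to infinity with a quadratic error.

\begin{lemma}\label{Energy}
If $Z$ is admissible, then $\int_{Z^\circ}(\tau^2+U^2\rho^2)\le C\eps F$. Moreover, in setting (I) each boundary near $S_0$ has exactly one filling.
\end{lemma}
\begin{proof}
Let $W_{bc}$ be the field $W_c$ associated with $X=X_b$. It is antisymmetric in $b$ and $c$. Put
\[
V=t^bX_b-t^1\sum_{c\ge2}t^cW_{1c},\qquad\beta=\max_{b,c}\,\sup_{\mathcal U}|W_{bc}|/U .
\]
In $\dv_\Pi V$ the terms $t^1\langle W_{1c},\n^\Pi t^c\rangle$ cancel. Lemma \ref{Killing} and $|t^\perp|\le\rho$ give
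\[
|\dv_\Pi V-\tau^2|\le C|t|\tau^2+C(\beta+|t|)U\rho\tau .
\]
The boundary integral of $V$ is $O(\eps F)$. In (I) it equals $\sum_\pm\pm\eps\Fl(Z,Y_\pm;\phi_1)$, and all integrals converge because $\rho=O(x^{m+1})$ and $\tau=O(x^m)$. Therefore
\begin{equation}\label{PreEnergy}
\int\tau^2\le C\eps F+C\sup|t|\int\tau^2+C(\beta+\sup|t|)\int U\rho\tau .
\end{equation}

In (I), both $\sup|t|$ and $\beta$ are as small as we wish, since $W_{bc}=0$ for the model fields $Ue_b$. Also $\Delta_ZU\ge U$. Multiplying by $U\rho^2$ and integrating by parts gives
\[
\int U^2\rho^2\le\int U^2|\n\rho|^2\le C\int\tau^2 .
\]
In (II), $|t|\le Cr$ and $\beta\le C$. The divergence theorem for $\rho^2$ times the radial vector field gives $\int\rho^2\le Cr^2\int\tau^2+CF^2$. In either setting the last two terms of \eqref{PreEnergy} can be absorbed, up to $O(F^2)$.

For uniqueness, run the argument with $\eps=0$ and a single boundary component. The boundary integral vanishes, so $\rho\equiv0$ and the filling is the fiber $\{t=0\}$.
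\end{proof}

\section{Existence of doubled minimal submanifolds}
\begin{proposition}\label{Doubling}
Let $Y$ be a connected nondegenerate filling and let $u=v_{\phi_1}$. Suppose that $u(p)\ne0$ and that $|u|$ has a nondegenerate critical point at $p$. Let $\eps\to0$ along a sequence, and let $Y_\pm$ be the fillings of $\Gamma_\pm=\sigma_\eps\pm\eps\phi_\eps$ on the branch of $Y$, where $\sigma_\eps\to0$ and $\phi_\eps\to\phi_1$. Assume that $\Gamma_+\sqcup\Gamma_-$ is a boundary. For small $\eps$ it has a filling $Z$ with the following properties.
\begin{enumerate}
\item $Z$ converges to $2Y$ as a varifold. Outside any fixed disc about $p$, it consists of normal graphs over $Y_\pm$ of size $O(F)$ in $x^\mu C^{2,\alpha}$.
\item There is a constant $c_m>0$ such that, for every $\phi$,
\[
F^{-1}\Fl(Z,Y_\pm;\phi)\longrightarrow\pm c_m|u(p)|^{m-2}\ev_{u(p)}(\phi).
\]
\end{enumerate}
\end{proposition}

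\begin{proof}
\textbf{Step 1: coordinates.} By Lemma \ref{Runge}, $Y_\pm$ are fibers of a fibration of type (II) near $p$. Let $\tilde p$ be a point of the central fiber close to $p$. On this fiber take coordinates $s$ centered at $\tilde p$, with $g_{ij}=\delta_{ij}+O(|s|^2)$ and $\det g_{ij}=1$. Replace $t$ by linear coordinates $y$, with the same first axis, that make the $X_b$ orthonormal at $\tilde p$. Extend $s$ by the time-one flows of the fields $y^bX_b$, $y\in\R^k$. These flows are normal to minimal fibers, so they preserve fiber volume.

In the coordinates $(s,y)$, the metric is Euclidean at the origin and the planes $\{y=\text{const}\}$ are minimal. Moreover
\begin{equation}\label{Gauge}
\det(g_{ij})\equiv1,\qquad g_{ib}\,y^b=0,\qquad Y_\pm=\{y=\pm he_1\},
\end{equation}
where $h=\eps(|u(\tilde p)|+o(1))$. In this proof $r=|s|$, and the coordinates are valid for $r\le2r_0$.

\textbf{Step 2: an approximate solution.} Let $C$ be the Euclidean catenoid, rotationally symmetric in $s$ and with small waist radius $a$, through the two spheres
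\[
\{r=r_0,\ y=\pm he_1+\beta_\pm\}.
\]
For $m\ge3$ we take $\beta_\pm=0$. For $m=2$, the $\beta_\pm\in\R^k$ are parameters with $|\beta|\le KF$, where $K$ is fixed below. We have $a^{m-1}/F\to c|u(\tilde p)|^{m-1}$ with $c=c(m)>0$. The tilt of $C$ is $O(Fr^{1-m})$ and its curvature is $O(Fr^{-m})$. Using a cutoff $\zeta_0$, interpolate between $C$ and $Y_\pm$ over $r_0\le r\le2r_0$. Call the result $Z_0$.

On $Z_0$ use H\"older norms at scale $r$. Normal fields carry the weight $r^{5/2-m}$ near the neck, and sources carry the weight $r^{1/2-m}$. Both carry the weight $x^\mu$ near infinity.

For $r\le r_0$, the mean curvature $H(Z_0)$ has two parts. The first is bounded by $r+|y|$ times the curvature of $C$. The second is a Christoffel term that vanishes on horizontal planes, so it is bounded by the tilt. For $r\ge2r_0$ we have $H(Z_0)=0$. Put $\Xi_{\pm b}=J_{Y_\pm}(\zeta_0X_b)$, which is supported in the interpolation region. Then
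\[
\Big\|H(Z_0)-\sum\beta_\pm^b\,\Xi_{\pm b}\Big\|\le C_0F ,
\]
with $C_0$ independent of $K$ once $\eps$ is small.

\textbf{Step 3: solution modulo a finite-dimensional space.} Let $\psi_1,\dots,\psi_m$ be the Jacobi fields of $C$ given by translation in $s$, cut off at $r=3a$. Lemma \ref{Linear} in the appendix inverts the linearized mean curvature operator, uniformly in $\eps$, modulo the $\psi_i$ and, if $m=2$, the $\Xi_{\pm b}$. On the ball $\|w\|\le CF$, the nonlinear terms have Lipschitz constant $O(Fa^{3/2-m})=O(a^{1/2})$. The contraction principle gives a normal graph $Z$ over $Z_0$, continuous in $(\beta,\tilde p)$, with
\begin{equation}\label{Projected}
\|w\|\le CF,\qquad H(Z)=\sum\lambda_i\psi_i+\sum\kappa_\pm^b\,\Xi_{\pm b},\qquad|\kappa-\beta|\le C_1F .
\end{equation}
Here $H(Z)$ is projected to the normal bundle of $Z_0$, and $\kappa$ is absent for $m\ge3$. The constant $C_1$ does not depend on $K$, and we fix $K=2C_1$.

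\textbf{Step 4: balancing.} Let $\zeta_1(r)$ be a cutoff at a small radius $r_1<r_0$, and put $I_j=\int_Z\dv_Z(\zeta_1\p_{s^j})$. For $r\le r_1$ we have, on $Z$,
\begin{gather*}
|y|\le C\min(r,\eps),\qquad|\n y|\le CFr^{1-m},\\
|y^\perp|\le CFr^{2-m},\qquad|\n y^\perp|\le CFr^{3/2-m}+o(F)r^{1-m}.
\end{gather*}
Put $\mathcal E=|y^\perp||\n y|+|y||\n y^\perp|$. Since $dA\asymp r^{m-1}dr$ on the two ends, these bounds give
\[
\int_{r\le r_1}\mathcal E\le C\eps Fr_1^{3/2}+o(\eps F),\qquad\int_{r\le r_1}r|\n y|^2=o(\eps F).
\]
By \eqref{Gauge}, $g_{ib}=O(|y|)$, $g_{i1}=O(|y^\perp|)$ and $g^{il}\p_jg_{il}=0$. Also $\p_jg_{il}=O(r)$ on $Z$. Hence
\[
\dv_Z\p_{s^j}=\tfrac12\tr_Z(\p_jg)=\tfrac12\p_jg_{bc}(0)\langle\n y^b,\n y^c\rangle+O(\mathcal E+r|\n y|^2).
\]
On the support of $\n\zeta_1$ each sheet is a graph over $s$, and
\[
\langle\n\zeta_1,\p_{s^j}\rangle\,dA=\big(\p_j\zeta_1+O(r_1^{-1}(\mathcal E+|\n y|^2))\big)\,ds .
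\]
The first term integrates to zero, and $\int|\n y|^2=O(F^2)$ over this region.

The functions $y^b$ are harmonic on $C$, and the flux of $C$ is $|S^{m-1}|a^{m-1}$. The correction $w$ changes $\langle\n y^b,\n y^c\rangle$ by $O(F^2r^{5/2-2m})$, whose integral is $o(\eps F)$. Therefore
\[
\int_Z\zeta_1\langle\n y^b,\n y^c\rangle=2h|S^{m-1}|a^{m-1}\,\delta^b_1\delta^c_1+o(\eps F).
\]
Finally, $\frac12\p_jg_{11}(0)=\p_j\log|u|(\tilde p)+o(1)$. Altogether,
\begin{equation}\label{Balance}
\frac{I_j}{2h|S^{m-1}|a^{m-1}}=\p_j\log|u|(\tilde p)+O(r_1^{1/2})+o(1).
\end{equation}

Let $\tilde p$ range over a small disc about $p$. Take $r_1$ small, and then $\eps$ small. By \eqref{Projected}, \eqref{Balance} and the nondegeneracy of the critical point, the map $(\beta,\tilde p)\mapsto(\kappa,I)$ has degree $\pm1$. So it has a zero. There $0=I_j=-\int\langle H(Z),\zeta_1\p_{s^j}\rangle$, and the matrix $\int\langle\psi_i,\p_{s^j}\rangle$ is close to a positive multiple of the identity in relative terms. Thus $\lambda=0$ and $Z$ is minimal. Shrinking the disc slowly as $\eps\to0$, we may assume that $\tilde p\to p$. This proves (1).

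\textbf{Step 5: the flux.} Let $w_\pm$ be the graph functions over $Y_\pm$. Subsequences of $w_\pm/F$ converge to Jacobi fields on $Y\setminus\{p\}$. By the bound on $w$, their leading singularity at $p$ is that of the catenoid. Since $Jw_\pm=O(F^2x^{2\mu})$ away from $p$, Green's formula moves \eqref{Flux} to a small sphere about $p$. As this sphere shrinks, we obtain
\[
F^{-1}\Fl(Z,Y_\pm;\phi)\to\pm|S^{m-1}|\lim\frac{a^{m-1}}F\,\Big\langle\frac{u(p)}{|u(p)|},v_\phi(p)\Big\rangle ,
\]
which is (2).
\end{proof}

\section{Proof of Theorem \ref{ConfThm}}
Suppose that $\omega_0$ and $\omega_0'$ are not proportional at $y_0\in\mathcal O$. They are then not proportional on some $m$-plane $P$. Choose an endomorphism $A$ of $P$ that is skew for $\omega_0'$ but not for $\omega_0$. Dilate at $y_0$, and consider the boundaries $\gamma_s=e^{sA}S_0$ for small $s$.

For the limit of $g'_\delta$, these are congruent ellipsoids. An ellipsoid bounds a minimal radial graph in the copy of $\Hh^{m+1}$ over $P$ \cite{HL}, and this graph is regular at infinity \cite{Lin,HJ}. It is nondegenerate. Indeed, dilation gives a positive Jacobi field of size $1/x$, while $J=\Delta-m$ in the remaining normal directions. So each $\gamma_s$ has a $g'_\delta$-filling whose volume tends, as $\delta\to0$, to a number independent of $s$.

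By Lemma \ref{Energy}, $\gamma_s$ has only one $g_\delta$-filling. The data agree, so it has the same volume. For even $m$, $\RV$ is unchanged by dilation. Letting $\delta\to0$, we find that the hyperbolic branch through $H_0$ has constant renormalized volume along $\gamma_s$.

Now $\Neu(H_0)=0$, and the normal velocity of $\gamma_s$ at $s=0$ is $\phi=\langle Ay,y\rangle$. This is a nonzero spherical harmonic of degree two, since $\tr A=0$. The corresponding Jacobi field is computed in the appendix of \cite{MK}. It is
\[
\frac{\phi}{x}\cdot\frac{{}_2F_1(-\frac m2,-\frac{m+1}2;\frac{1-m}2;x^2)+c\,x^{m+1}}{(1-x^2)^{m/2}},\qquad c=-\frac{\Gamma(1+\frac m2)\Gamma(\frac{1-m}2)}{\Gamma(\frac12)}\ne0 .
\]
So the derivative of $\Neu$ is $c\phi$. By \eqref{FirstVar}, the second derivative of $\RV$ along $\gamma_s$ is $-(m+1)c\int\phi^2\ne0$. This is a contradiction. \qed

\section{Proof of Theorem \ref{CollarThm}}
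The first three subsections apply to both settings of \S\ref{Fibrations}. We will use them again for Theorem \ref{GlobalThm}.

\subsection{Small flux comes from finitely many points}
\begin{proposition}\label{Sources}
Let $\eps\to0$ along a sequence. Suppose that the fibrations converge, with central fibers tending to a connected nondegenerate $Y$, and that $Z=Z_\eps$ is admissible. Suppose that $F^{-1}\Fl(Z,Y_+;\phi)$ converges to $\Upsilon(\phi)$ for every $\phi$. Then
\[
\Upsilon=\sum_{j=1}^N\ev_{\xi_j},
\]
where $\xi_j$ is a positive multiple of $X_1(q_j)$ and $q_j\in Y\cap\overline{\mathcal U}$. In setting (I), the distance from $q_j$ to $o$ is bounded in terms of $R$ and the bound on $F^{-1}\Fl(Z,Y_\pm;\phi_1)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: finitely many necks.} Fix $\kappa\in(0,1)$ and put $\mathcal Z=Z^\circ\cap\{\rho\ge\kappa\eps\}$. Let
\[
\varphi=\min\{1,(4\rho/\kappa\eps-1)_+\},
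\]
which vanishes near $\p_\pm$. By Lemma \ref{Energy},
\begin{equation}\label{Budget}
|\supp\varphi|+\int U^2(\varphi^2+|\n\varphi|^2)\le CF/\eps\longrightarrow0 .
\end{equation}
We use the isoperimetric inequality $|\Omega|^{1-1/m}\le C|\p\Omega|$ for domains of small volume in a minimal submanifold \cite{MS,HS}. For a Lipschitz function $\psi$ with small support in a unit ball, it gives
\begin{equation}\label{Sobolev}
\int\psi^2\le C|\supp\psi|^{2/m}\int|\n\psi|^2,\qquad\int|\n\psi|^2\ge c\Big(\int_{|\{\psi\ge1\}|}^1v^{2/m-2}\,dv\Big)^{-1}.
\end{equation}
The second inequality follows from the coarea formula and the Cauchy--Schwarz inequality.

Let $z\in\mathcal Z$. Then $\varphi=1$ on $Z^\circ\cap B(z,c\eps)$, which has volume at least $c\eps^m$ by the monotonicity formula. Apply \eqref{Sobolev} to $\varphi$ times a cutoff in $B(z,\varrho)$, for fixed small $\varrho$. The second inequality bounds its energy below by $cF/\eps$. The first, with \eqref{Budget}, shows that $\varphi^2$ has integral $o(F/\eps)$ on this ball, so the cutoff error is negligible. Thus, for small $\eps$,
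\[
\int_{B(z,\varrho)}|\n\varphi|^2\ge cF/\eps,
\]
with $c$ independent of $\varrho$.

Comparing with \eqref{Budget}, we see that $U$ is bounded on $\mathcal Z$. We also see that the number of $2\varrho$-separated points of $\mathcal Z$ is eventually bounded independently of $\varrho$. Moreover $\sup_{\mathcal Z}\rho\to0$, by monotonicity and $\int\rho^2\to0$. So, along a subsequence, $\mathcal Z$ accumulates only at a finite set $\{q_j\}\subset Y$. Applying \eqref{Sobolev} to cutoffs of $(\rho-\kappa\eps/2)_+$ also gives
\begin{equation}\label{SmallMiddle}
\int_{\mathcal Z}\rho^2=o(\eps F).
\end{equation}

\textbf{Step 2: the limit of the flux.} Let $\bar t=t^1+\lambda\cdot t^\perp$ for some $\lambda\in\R^{k-1}$. Let $\chi$ be nondecreasing, equal to $0$ below $-\frac12$ and to $1$ above $\frac12$. For $\kappa$ small in terms of $\lambda$, the function $\chi'(\bar t/\eps)$ is supported in $\mathcal Z$. On the support of $\chi(\bar t/\eps)$ we have $|t-t_+|\le C\rho$.

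Put $\tilde X=X-(t-t_+)^bW_b$. On that support, Lemma \ref{Killing} gives $|\dv_Z\tilde X|\le C(\tau^2+U\rho\tau)$. Apply the divergence theorem to $\chi(\bar t/\eps)\tilde X$. By \eqref{BoundaryFlux} and Lemma \ref{Energy},
\[
\Fl(Z,Y_+;\phi)=\eps^{-1}\int\chi'(\bar t/\eps)\langle\n^Z\bar t,\tilde X\rangle+O(\eps F).
\]
The terms with $W_b$ contribute at most $C\eps^{-1}\int_{\mathcal Z}\rho\tau$, which is $o(F)$ by \eqref{SmallMiddle}. Both $X$ and $\n\bar t$ are normal to the fibers. Hence
\[
F^{-1}\Fl(Z,Y_+;\phi)=\int\langle X,d\Theta_\eps\,\n\bar t\rangle+o(1),\qquad d\Theta_\eps=\frac{\chi'(\bar t/\eps)}{\eps F}\,P_NP_{TZ}P_N\,dA .
\]
The measure $\Theta_\eps$ takes values in nonnegative symmetric matrices. Its mass is at most $C(\eps F)^{-1}\int\tau^2\le C$. A subsequence converges to $\sum\Theta_j\delta_{q_j}$. So $\Upsilon=\sum\ev_{\xi_j}$, with $\xi_j=\Theta_j\n\bar t$ and $d\bar t(\xi_j)\ge0$.

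By Lemma \ref{Runge} this representation is unique, so the $\xi_j$ do not depend on $\lambda$. Since $dt^1(\xi_j)+\lambda\cdot dt^\perp(\xi_j)\ge0$ for all $\lambda$, each $\xi_j$ is a nonnegative multiple of $X_1(q_j)$. Discard the zero terms. The bound on $q_j$ is the bound on $U$ from Step 1, with $\lambda=0$.
\end{proof}

\subsection{Matching points}
Let $Y$ and $Y'$ be connected nondegenerate fillings of the same boundary. Fix orthonormal frames of their normal bundles over the regions in use, so that normal vectors can be compared. Call $p\in Y$ \textbf{good} if, for every nonzero $\xi\in N_pY$, $\ev_\xi$ is a finite sum $\sum\ev'_{\xi_j}$ over distinct points, with each $\xi_j$ within $30^\circ$ of $\xi$. Define good points of $Y'$ symmetrically.

\begin{lemma}\label{Match}
If $p$ is good, and so are all the points of $Y'$ occurring in these sums, then $E_p=E'_q$ for a unique $q\in Y'$.
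\end{lemma}
\begin{proof}
By Lemma \ref{Runge}, $\ev_\xi=\sum_q\ev'_{L_q\xi}$ for finitely many nonzero linear maps $L_q$. Each $L_q\xi$ is zero or within $30^\circ$ of $\xi$. Such a map is invertible. Otherwise, some $\xi$ nearly orthogonal to its image would have $L_q\xi\neq0$. In the same way, $\ev'_\zeta=\sum_{\tilde p}\ev_{L'_{q\tilde p}\zeta}$ for $\zeta\in N_qY'$, where each $L'_{q\tilde p}$ is zero or invertible.

For $\tilde p\ne p$, directness gives $\sum_qL'_{q\tilde p}L_q\xi=0$. Every nonzero term is within $60^\circ$ of $\xi$, so all terms vanish. Thus $E'_q\subset E_p$, and equality holds by dimension.
\end{proof}

\subsection{From matched points to isometries}
\begin{proposition}\label{Contact}
Let $Y_\gamma$ and $Y'_\gamma$ be branches of connected fillings. Suppose that for every $(\gamma,p)$ near a given pair, with $p\in Y_\gamma$, there is a point $\Phi(\gamma,p)\in Y'_\gamma$ in a fixed compact set such that $E_p=E'_{\Phi(\gamma,p)}$. Let $\gamma$ range over any sufficiently large finite-dimensional family. Then $\Phi$ is smooth, and $T_pY_\gamma\mapsto T_{\Phi}Y'_\gamma$ defines a local diffeomorphism $\Psi$ of Grassmann bundles.
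\begin{enumerate}
\item If $(m,n)\ne(2,2)$, then $\Phi(\gamma,p)=\psi(p)$ for a local homothety $\psi$.
\item If $(m,n)=(2,2)$, identify planes with their unit normals. There is a function $\Lambda$, depending continuously on the $1$-jet of $\Psi$ and on the metrics, that is constant along the geodesic flow. It vanishes exactly where $d\Psi$ preserves vertical spaces. If $\Lambda\equiv0$, the conclusion of (1) holds.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{Runge} and compactness, a large family realizes all admissible $2$-jets and makes $p\mapsto E_p$ and $q\mapsto E'_q$ embeddings on the compact sets concerned. So $\Phi$ is smooth, and it is a local diffeomorphism in $p$.

Let $\mathcal I$ be the manifold of pairs $(\gamma,p)$. The map $(\gamma,p)\mapsto T_pY_\gamma$ is a submersion to the Grassmann bundle. It pulls the contact distribution back to $\{v_{\dot\gamma}(p)=0\}$. The contact distribution has no Cauchy characteristics, so the fibers of the submersion are the characteristic leaves of this pullback. Since $E_p=E'_\Phi$, the analogous submersion for $g'$ gives the same distribution, and hence the same fibers. So $\Psi$ is well defined and preserves the contact distributions.

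At a plane $\Pi=T_pY_\gamma$, split the contact space as $\Pi\oplus\operatorname{Hom}(\Pi,\Pi^\perp)$, where the first summand is tangent to the lift of $Y_\gamma$. Do the same for $Y'_\gamma$. The Levi form is $\alpha_1\xi_2-\alpha_2\xi_1$. The map $\Psi$ preserves it up to an isomorphism $c$ of normal spaces, so
\[
d\Psi(\xi,\alpha)=\big(a(\xi+S\alpha),\,c\,\alpha a^{-1}\big),\qquad\alpha_1S\alpha_2=\alpha_2S\alpha_1 ,
\]
for an invertible $a$ and a linear map $S$. Vertical spaces are preserved exactly when $S=0$.

If $k\ge2$, take $\alpha_1,\alpha_2$ of rank one with independent images. This gives $S=0$, which is B\"acklund's classical argument.

If $k=1$, then $S$ is a symmetric matrix. The lifts of the other members of the family through $\Pi$ are tangent to the graphs of all small trace-free symmetric matrices $Q$. Their images are the graphs of $c\,a^{-T}Q(1+SQ)^{-1}a^{-1}$, which must be trace-free. To first order in $Q$, this says that $a$ is conformal. To second order, it says that $\tr(QSQ)=0$. So $S_{ii}+S_{jj}=0$ for $i\ne j$, in every orthonormal basis. For $m\ge3$ this gives $S=0$. For $m=2$ it gives $\tr S=0$.

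Suppose that $S\equiv0$. Then $\Psi$ covers a local diffeomorphism $\psi$, and $\Phi=\psi(p)$. In any codimension, preservation of trace-free second fundamental forms shows that $d\psi$ is conformal on an open set of $m$-planes. So $\psi^*g'=e^{2\sigma}g$. The same submanifolds are minimal for both metrics, so $\n\sigma$ is tangent to all these planes. Hence $\sigma$ is constant.

It remains to treat $m=n=2$. On the unit tangent bundle, let $\theta$ be the contact form and $\mathcal R$ the geodesic field. Then $\Psi^*\theta'=c\,\theta$. Along $Y_\gamma$ the map $\Phi$ is conformal, and $v'_\phi\circ\Phi=c\,v_\phi$. Comparing the two Jacobi equations, and using that $1$-jets are arbitrary, gives $dc=0$ along $Y_\gamma$. The tangent planes of the lifts span the contact spaces. So $c$ is constant, and $\Psi_*\mathcal R=c\,\mathcal R'$.

Let $\Omega$ be the pullback of the area form of $\Pi$, and put $\Sigma=\mathcal L_{\mathcal R}\Omega$. On the lift of a surface, $\Sigma$ is the mean curvature times the area form. On a contact space, the $2$-forms that vanish on an open set of trace-free symmetric graphs are spanned by $\Sigma$ and $d\theta$. Both have zero wedge product with $\Omega$. Therefore $\Omega\wedge\Psi^*\Sigma'=0$ on contact spaces, and symmetrically $\Sigma\wedge\Psi^*\Omega'=0$. Define $\Lambda$ by
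\[
\theta\wedge\Omega\wedge\Psi^*\Omega'=\Lambda\,\theta\wedge d\theta\wedge d\theta .
\]
Applying $\mathcal L_{\mathcal R}$ gives $\mathcal R\Lambda=0$. Finally, $\Lambda=\pm\frac12\det a\det S$, and $\det S=-\frac12|S|^2$ because $S$ is symmetric and trace-free.
\end{proof}

\subsection{Conclusion of the proof}
We work over a compact subset of $\mathcal O$. Since $\omega_0=\omega_0'$, the same dilations make both metrics converge to $g_\Hh$. Let $\delta$ be small and let $\gamma$ be close to $S_0$. By Lemma \ref{Energy}, $\gamma$ has unique fillings $Y_\gamma$ and $Y'_\gamma$. Their volumes agree for all such $\gamma$, and hence so do their first variations.

\textbf{Points are good.} Let $p\in Y_\gamma$ be within distance $R$ of $o$, and let $\xi\in N_pY_\gamma$ be a unit vector. Choose the model in (I) with $p_0$ close to $p$ and $e_1$ close to $\xi$. A small correction of $\phi_1$ arranges that $u=v_{\phi_1}$ satisfies $u(p)=\xi$ and $\n^\perp u(p)=0$. The critical point of $|u|$ at $p$ is nondegenerate, because $|u|$ is $C^2$-close to $U$ there.

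Choose $\Gamma_\pm$ as in Proposition \ref{Doubling}, with $\Gamma_+\sqcup\Gamma_-$ generic. Let $Z$ be the resulting filling and $Z'$ its partner. The first variations agree for $Z,Z'$ and for $Y_\pm,Y'_\pm$. Subtracting gives
\begin{equation}\label{SameFlux}
\Fl(Z',Y'_\pm;\phi)=\Fl(Z,Y_\pm;\phi).
\end{equation}
So $Z'$ is admissible. Propositions \ref{Doubling} and \ref{Sources} give $\ev_\xi=\sum\ev'_{\xi_j}$, where $\xi_j$ is a positive multiple of $v'_{\phi_1}(q_j)$. The points $q_j$ lie within a distance $R'=R'(R)$ of $o$. Since $v'_{\phi_1}$ is close to $Ue_1$, the point $p$ is good.

Apply this with $R=1$, and then with the metrics exchanged and $R=R'(1)$. By Lemma \ref{Match}, $\Phi(\gamma,p)$ is defined for all $(\gamma,p)$ close to $(S_0,o)$ once $\delta$ is small. As $\delta\to0$, the embeddings $p\mapsto E_p$ and $q\mapsto E'_q$ have the same limit. So $\Phi$ tends smoothly to the identity in the dilated coordinates.

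\textbf{The map $\Phi$ is locally a homothety.} This is Proposition \ref{Contact}, unless $m=n=2$. In that case, take a pair very close to $(S_0,o)$ and follow its normal geodesic down to $\p M$. The planes orthogonal to the geodesic stay nearly horizontal. Each is tangent to the filling of a dilated copy of $\gamma$, with slightly adjusted center and scale. This gives a path of pairs along which $\Lambda$ is constant and $\delta\to0$. Since $\Psi$ tends to the identity, $\Lambda=0$.

\textbf{The local maps agree.} Let $p=(x,y)$ with $x$ small, and let $P\subset T_y\p M$ be an $m$-plane. Dilate by $\delta=x$ in $\omega_0$-normal coordinates at $y$. Adjusting the radius of $S_0$ and translating it perpendicular to $P$, we obtain a sphere $\gamma(p,P)$ whose filling contains $p$. It depends smoothly on $(p,P)$.

The point $\psi(p)=\Phi(\gamma(p,P),p)$ is locally independent of $P$, and the Grassmannian is connected. So $\psi$ is a well-defined local homothety. It approaches the identity in $C^1$, measured in $g$, as $x\to0$. Hence it is a local isometry.

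The functions $-\log x$ and $-\log(x'\circ\psi)$ have gradients of unit length, and their difference tends to zero at infinity. Along the gradient lines of either one, which run to infinity, that function grows at least as fast as the other. So each is bounded above by the other, and they are equal. Thus $\psi$ preserves $x$ and takes each vertical line to the vertical line with the same endpoint. It is the identity in the coordinates \eqref{NormalForm}. \qed

\section{Proof of Theorem \ref{GlobalThm}}
By Theorems \ref{ConfThm} and \ref{CollarThm}, we may identify collars of $M$ and $M'$. Call a connected filling $Y$ \textbf{determined} if this identification extends to a local isometry $\psi_Y$ from an immersed tubular neighborhood of $\overline Y$ into $M'$. The germ of $\psi_Y$ is unique. Being determined is an open condition, and it holds for members of $\mathcal S$ inside the collar. To prove (1), we show that a limit $Y_\infty\in\mathcal S$ of determined fillings is determined. Suppose that it is not.

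\subsection{Reduction to one point}
Choose a finite-dimensional space $\mathcal B$ of boundaries near $\p Y_\infty$ that contains a determined one. By Lemma \ref{Runge} and compactness, we can arrange that on the compact part $\{x\ge x_1\}$ of each nearby $Y_\gamma$:
\begin{itemize}
\item $\mathcal B$ realizes all admissible $2$-jets;
\item $E_z\cap E_{\tilde z}=0$ in $\mathcal B^*$ for $z\neq\tilde z$ (nearby pairs are handled by the $1$-jets).
\end{itemize}
Here $x_1$ is so small that $Y_\gamma\cap\{x\le 2x_1\}$ is a collar of $\gamma$ inside the identified region. Give $\mathcal B$ a Sobolev norm of high order. There is then a small closed ball $\mathbb B\subset\mathcal B$ whose interior points are determined, with a boundary point $\gamma_*$ that is not. Write $Y_*=Y_{\gamma_*}$.

For $\gamma$ in the interior of $\mathbb B$ and $z\in Y_\gamma$, put $G(\gamma,z)=\psi_{Y_\gamma}(z)$. All derivatives of a local isometry are bounded on compact sets in terms of the two metrics, and $M'$ is complete. So $G$ extends smoothly to $\gamma\in\mathbb B$. The map $G(\gamma_*,\cdot)$ defines a $g'$-filling $Y'_*$ with the same Jacobi operator as $Y_*$. It is therefore nondegenerate and lies on a branch $Y'_\gamma$.

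Let $\ell\in\mathcal B^*$ be the conormal of $\p\mathbb B$ at $\gamma_*$, and suppose that $\ell\notin E_z$. Near $(\gamma_*,z)$, the projection $(\gamma,z)\mapsto z$ is then a submersion also on $\{\gamma\in\p\mathbb B\}$. So its fibers over $\mathbb B$ are locally connected half-spaces. The map $G$ is constant on them, and it defines a local isometry on a full neighborhood of $z$. These local isometries agree with one another and with the collar identification.

In the compact part there is at most one point $z_*$ with $\ell\in E_{z_*}$, and there must be one because $Y_*$ is not determined. We have thus obtained a local isometry $\psi$ on a neighborhood of $\overline Y_*\setminus\{z_*\}$. Put $z'_*=G(\gamma_*,z_*)$. The situation is symmetric in $g$ and $g'$.

\subsection{Locating the partners}
Fix a small $r$. Let $\gamma$ be any boundary close enough to $\gamma_*$, in terms of $r$. Let $Z$ be either $Y_\gamma$, or a doubling of $Y_\gamma$ with small $\eps$ and neck within $r/4$ of $z_*$. Assume that $\p Z$ is generic, and let $Z'$ be its partner. Cut $Z$ at distance $r$ from $z_*$ into $Z_{\rm in}$ and $Z_{\rm ext}$. The one or two sheets of $Z_{\rm ext}$ are connected and lie in the domain of $\psi$.

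By \eqref{FirstVar} and (B), $Z'=Z$ near infinity. Consider the pairs of points of $Z_{\rm ext}$ and $Z'$ at which $\psi(Z)$ and $Z'$ have the same germ. By unique continuation they form a covering of $Z_{\rm ext}$. It has one sheet, since distinct points of $Z'$ have distinct germs. So $\psi$ lifts to a local isometry $Z_{\rm ext}\to Z'$.

This lift is injective. If two points have the same image, then by unique continuation $\psi(Z)$ overlaps itself on neighborhoods of them of a definite size. The sheets of $\psi(Z_{\rm ext})$ are graphs that converge to a part of $Y'_*$, whose points have distinct germs. So the two points lie on different sheets, over the same point of $Y'_*$. These sheets then coincide up to infinity, which our definition of a boundary excludes.

Since $\RV(Z)=\RV(Z')$, the rest of $Z'$ is a compact piece with the same volume as $Z_{\rm in}$. This volume is $O(r^m)$. By the monotonicity formula, the piece lies in $B(z'_*,Cr)$.

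First take $Z=Y_\gamma$. The compact piece and an adjacent annulus in $\psi(Y_\gamma)$ have volume ratio close to one in a fixed ball about $z'_*$. By Allard's theorem \cite{Allard} they form a graph with uniform estimates. As $\gamma\to\gamma_*$, this graph converges to $Y'_*$ by unique continuation. Hence $Z'=Y'_\gamma$. By density, for all $\gamma$ near $\gamma_*$, the filling $Y'_\gamma$ equals $\psi(Y_\gamma)$ outside the small disc and has the same first variation as $Y_\gamma$.

Now take $Z$ to be a doubling. We conclude that \eqref{SameFlux} holds, and that $Z'$ is admissible in setting (II) for the ball $B(z'_*,Cr)$.

\subsection{Crossing the point}
Let $p\in Y_\gamma$ be close to $z_*$, and let $\xi\in N_pY_\gamma$ be a unit vector. By Lemma \ref{Runge}, there is $\phi_1$ such that $u=v_{\phi_1}$ has $u(p)=\xi$, $\n^\perp u(p)=0$ and $\langle\n^2u(p),\xi\rangle$ nondegenerate. We can choose it with bounds independent of $r$. For small $r$ and $\gamma$ near $\gamma_*$, the field $v'_{\phi_1}$ is within $30^\circ$ of $\xi$ on $B(z'_*,Cr)$.

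Propositions \ref{Doubling} and \ref{Sources} now show that $p$ is good. Exchanging the metrics and replacing $r$ by a fixed multiple shows that the points $q_j$ are good too. By Lemma \ref{Match}, $\Phi$ is defined near $(\gamma_*,z_*)$. It equals $G$ for $\gamma$ in the interior of $\mathbb B$, because $\psi_{Y_\gamma}$ takes $v_\phi$ to $v'_\phi$.

If $m=n=2$, then $\Lambda=0$ for these $\gamma$. Lift the geodesic field to the manifold of pairs $(\gamma,p)$. The lift has nonzero normal velocity at $z_*$, and $\ell\in E_{z_*}$, so it is transverse to $\p\mathbb B$. Every nearby flow line therefore meets the interior of $\mathbb B$. Hence $\Lambda\equiv0$ near $(\gamma_*,z_*)$.

In all cases Proposition \ref{Contact} gives a homothety on a neighborhood of $z_*$. It agrees with $G$, so it is an isometry and extends $\psi$. Thus $Y_*$ is determined. This contradiction proves (1).

For (2), let $\psi(q)$ be the value of $\psi_{Y_q}$ at the chosen point. By continuity of the choice and uniqueness of the germs, $\psi:M\to M'$ is a local isometry. It is a covering, because $M$ is complete. It agrees with $\psi_{Y_q}$ along all of $Y_q$, so it is the identity on the connected collar. The complement of the collar is compact, so points far out in $M'$ have exactly one preimage. Hence $\psi$ is an isometry. \qed

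\section{Applications}
\begin{proof}[Proof of Corollary \ref{FoliationCor}]
The normal velocity $u$ of the leaves is a Jacobi field of size $1/x$ that does not change sign. By the maximum principle we may take it to be positive. If $w\in\ker J$, then $w/u$ tends to zero at infinity and satisfies an equation with no zeroth-order term, so $w=0$. Thus the leaves are nondegenerate. They leave every compact set as $s\to0$. Apply Theorem \ref{GlobalThm}, taking $Y_q$ to be the leaf through $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HypCor}]
Hyperbolic space is fibered by the totally geodesic $m$-planes orthogonal to a fixed copy of $\Hh^k$. If $g$ is close to the hyperbolic metric, their boundaries have nearby nondegenerate $g$-fillings by (A). The estimates are uniform, because the small spheres in this family are handled by dilation. The new fillings are thus the images of the old ones under a map uniformly $C^1$-close to the identity. Such a map is a diffeomorphism, so they again fiber $M$. Apply Theorem \ref{GlobalThm}.
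\end{proof}

\section{Appendix}
\subsection{Jacobi fields on the catenoid}\label{CatJac}
Let $C\subset\R^{m+1}\subset\R^{m+k}$ be a catenoid. Its Jacobi operator is the scalar Jacobi operator in one normal direction, and the Laplacian in the other $k-1$. We find the Jacobi fields that are $O(r^{5/2-m})$ by separating variables.

In spherical harmonics of positive degree, such fields decay at both ends. The harmonic components then vanish by the maximum principle. For the scalar operator, degree one gives the translations in $s$. Their radial factor is positive and decays like $r^{1-m}$, while an independent solution grows linearly. Comparison with this positive factor excludes the higher degrees.

In degree zero there are $2k$ solutions, given by translation in $y$, dilation, and rotation of the axis. For $m\ge3$, no nontrivial combination of them decays at both ends. For $m=2$, all of them grow at most logarithmically.

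So the space in question has dimension $m$ if $m\ge3$, and $2+2k$ if $m=2$. Let $\psi_i$ be a basis, beginning with the $m$ translations, cut off at $r=3a$.

\subsection{The linearized operator}
We use the notation and norms from the proof of Proposition \ref{Doubling}. Let $L$ be the linearized mean curvature operator of $Z_0$.

\begin{lemma}\label{Linear}
For small $\eps$ and every source $\varsigma$, there is a unique solution $(w,\lambda,\kappa)$ of
\[
Lw=\varsigma+\sum_{i\le m}\lambda_i\psi_i+\sum\kappa_\pm^b\,\Xi_{\pm b},\qquad\int\langle w,\psi_i\rangle=0\ \text{ for all }i,
\]
where $\kappa$ is present only for $m=2$. It satisfies
\[
\|w\|+\Big\|\sum\lambda_i\psi_i\Big\|+|\kappa|\le C\|\varsigma\|,
\]
with $C$ independent of $\eps$, $\tilde p$ and $K$ for $\eps<\eps_0(K)$.
\end{lemma}
\begin{proof}
There are as many multipliers as constraints, and $L$ has index zero. So it suffices to prove the estimate. If it fails, there is a sequence with $\eps\to0$, left side equal to one, and $\|\varsigma\|\to0$. We take limits in four regions.

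On either sheet, the limit solves $Jw=\sum\kappa^bJ(\zeta_0X_b)$ on $Y\setminus\{\tilde p\}$ and is $O(r^{5/2-m})$. This singularity is weaker than that of the Green's function, so it is removable. By nondegeneracy, $w=\sum\kappa^b\zeta_0X_b$. If $m=2$, then $w(\tilde p)=0$ forces $\kappa=0$. So the limit vanishes for every $m$.

At scale $a$, the rescaled limit solves $J_Cw=\sum\lambda_i\psi_i$ on the catenoid and is $O(r^{5/2-m})$. Pairing with the translation fields produces no boundary terms and gives $\lambda=0$. Then $w=0$, by \S\ref{CatJac} and the constraints.

At scales between $a$ and $1$, the limit is harmonic on $\R^m\setminus\{0\}$ and bounded by $r^{5/2-m}$. It vanishes because this exponent is not an integer.

Near infinity, $x^\mu$ and the constants are strict supersolutions for $|w|$. So the weighted supremum there is controlled by $\|\varsigma\|$ and the values of $w$ on a fixed compact part of the sheets.

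Thus the multipliers and the weighted supremum of $w$ tend to zero. The Schauder estimates give $\|w\|\to0$, a contradiction.
\end{proof}

\end{document}
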